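\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\title{Cantor Sets and Their Centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ubd}{\overline{\dim}_B}
\newcommand{\lbd}{\underline{\dim}_B}

\begin{document}

\begin{abstract}
Suppose that $B\subseteq\R$ contains a scaled copy of the middle-third Cantor set around each point of a nonempty set $S$. We prove that $\dim_H(B)\geq\alpha+(1-\alpha)\dim_H(S)$, where $\alpha=\log2/\log3$, and that this is sharp for every value of $\dim_H(S)$. In particular, a nonempty set containing such a copy around each of its own points has Hausdorff dimension $1$. This solves a problem of Keleti and Shmerkin, for which Hochman had obtained the lower bound $\alpha+\delta$. We also determine the sharp bounds for packing and box-counting dimension, in $\R^n$ as well as in $\R$, and solve the Keleti--Shmerkin problem for every self-similar subset of the line with more than one point. The main tool is a lemma forcing the digits of the radius, in contrast with the digit construction used by Thornton for cubes and their centers.
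\end{abstract}

\maketitle

\section{Introduction and Statements of Results}\label{sec:intro}

\subsection{Introduction}

Given $T\subseteq\R^n$, say that $B$ contains a \emph{scaled copy of $T$ around $x$} if $x+rT\subseteq B$ for some $r>0$. How small can $B$ be if this holds for every $x$ in a set $S$ of prescribed size? When $T$ is a skeleton of a cube, the answer was found by Keleti, Nagy and Shmerkin \cite{KNS} in the plane, and by Thornton \cite{Th} and Chang, Cs\"ornyei, H\'era and Keleti \cite{CCHK} in general. See also \cite{Me} for the discrete problem and \cite{Ke} for a survey.

Much less is known when $T$ is a Cantor set. {\L}aba and Pramanik \cite{LP} constructed Cantor sets for which $B$ has positive measure whenever $S$ does. M\'ath\'e constructed others, of any dimension $d\in(0,1)$, for which $S=\R$ is compatible with $\dim_H(B)=\frac{1+d}{2}$ (see \cite[Section 3]{Ke}). Neither construction says anything about the middle-third Cantor set $C$, which we center at the origin and whose dimension is
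\[\alpha=\frac{\log 2}{\log 3}=0.6309\ldots.\]
Keleti and Shmerkin asked how small a nonempty set $Y\subseteq\R$ can be if it contains a scaled copy of $C$ around each of its own points. Hochman \cite{Ho} studied this problem and showed that the trivial bound $\dim_H(Y)\geq\alpha$ can be improved by some $\delta>0$.

The table lists the lower bounds for $T=C$ and $\dim_H(S)=s>0$ that we know of. They assume some regularity of the sets, and the last two come from projecting the graph of the radius function, as explained in \cite[Section 3]{Ke}.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c}
Source & Lower bound for $\dim_H(B)$\\ \hline
Hochman \cite{Ho} & $\alpha+\delta(s)$\\
M\'ath\'e, using Bourgain's projection theorem \cite{Bo} & $\frac s2$\\
The Ren--Wang projection theorem \cite{RW} & $\min\{s,\frac{\alpha+s}{2}\}$
\end{tabular}
\end{center}

Even for $S=\R$ the best explicit entry is $0.815\ldots$. We show that the correct bound is $\alpha+(1-\alpha)s$.

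Our argument can be compared with the digit construction of \cite[Lemma 2.1]{Th}, which extends one in \cite{KNS}. There each digit of the radius $r$ is spent on one constraint, namely that one of the numbers $x_j\pm r$ should land in a thin set. A cube imposes boundedly many constraints, so there are plenty of digits to go around and $B$ can be small. A Cantor set is a sum of vertex sets of cubes, one for each generation, so at any resolution it has as many generations as $r$ has digits. We prove that each generation really does use up a digit: for a copy to detect an oscillation of $B$, it must have essentially one prescribed digit of $r$ per generation. The freedom to choose $r$ is then almost worthless, and the problem reduces to one about a single radius. That problem is solved by a product inequality, whose role resembles that of the Kruskal--Katona theorem in \cite{Th}.

Three ideas are borrowed. For a pure exponential, our count of radii is the argument of Erd\H{o}s \cite{Er} and Kahane \cite{Ka}; the new point is to carry it out for arbitrary functions. Applying that argument to a sparse set of generations, while keeping the others for a different purpose, is a device of Shmerkin \cite{Sh}. Finally, the treatment of a single radius through a three-point inequality follows Oberlin's work on convolutions and sums with the Cantor set \cite{Ob1,Ob2}.

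\subsection{Notation}

For $0<\rho\leq\frac13$ let $\mu_\rho$ be the law of $\sum_{i\geq1}\sigma_i\rho^i$, where the $\sigma_i$ are independent and uniform in $\{-1,1\}^n$. Its support is the Cartesian power $C_\rho^n$ of a Cantor set $C_\rho\subseteq\R$, and $C=C_{1/3}$. Put
\[T_rf(x)=\int f(x+ry)\,d\mu_\rho(y),\qquad M_vf(x)=\frac{f(x+v)+f(x-v)}{2}.\]
Thus $T_r$ is the product of the commuting averages $M_{r\rho^ie_\ell}$ over $i\geq1$ and $1\leq\ell\leq n$, where $e_1,\dots,e_n$ is the standard basis. We call $i$ the \emph{generation} of the factor. We write
\[\gamma=\frac1{1-\alpha}=\frac{\log3}{\log(3/2)}=2.709\ldots.\]

For a set $X$, $\#X$ is its cardinality, $|X|$ its outer Lebesgue measure, $X(\delta)$ its $\delta$-neighborhood, and $\cN(X,\delta)$ the least number of closed balls of radius $\delta$ that cover it. The \emph{spectrum} of a function is the support of its Fourier transform, normalized so that $e^{ix\cdot\xi}$ has spectrum $\{\xi\}$. The letters $A$ and $c$ denote positive constants that may change from line to line. These constants, and those in $O(\cdot)$, may depend on $n$, $\rho$ and any subscripts. We use $\dim_H$, $\dim_P$, $\lbd$ and $\ubd$ for Hausdorff, packing, and lower and upper box-counting dimension, and $\dim_B$ when the last two agree. The sets $B$, $S$, $K$ and $Y$ below need not be measurable.

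\subsection{Main Results}

\begin{thm}\label{int:bounds}
Let $B,S\subseteq\R^n$ be nonempty, and suppose that $B$ contains a scaled copy of $C^n$ around every point of $S$. Then
\begin{enumerate}
\item $\dim_H(B)\geq\alpha n+(1-\alpha)\dim_H(S)$,
\item $\dim_P(B)\geq\alpha n+(1-\alpha)\dim_P(S)$, and
\item if $B$ is bounded, $\ubd(B)\geq\max\{\alpha n,\ubd(S)\}$, and likewise for $\lbd$.
\end{enumerate}
\end{thm}

None of these inequalities can be improved.

\begin{thm}\label{int:con}
For every $s\in[0,n]$ and each of the four notions of dimension, there are compact sets $B,S$ as in Theorem \ref{int:bounds} such that $S$ has dimension $s$ and equality holds in the corresponding bound.
\end{thm}

Taking $B=S=Y$ in Theorem \ref{int:bounds} answers the question of Keleti and Shmerkin.

\begin{cor}\label{int:KS}
If a nonempty set $Y\subseteq\R^n$ contains a scaled copy of $C^n$ around each of its points, then $\dim_H(Y)=n$.
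\end{cor}

The Hausdorff bound holds for arbitrary families of copies. The second part of the next theorem is an analogue of Wolff's theorem on unions of circles \cite{Wo}.

\begin{thm}\label{int:family}
Let $K\subseteq\R^n\times(0,\infty)$ be nonempty, and suppose that $x+rC^n\subseteq B$ for all $(x,r)\in K$.
\begin{enumerate}
\item If $\dim_H(K)\leq n$, then $\dim_H(B)\geq\alpha n+(1-\alpha)\dim_H(K)$.
\item If $\dim_H(K)>n$, then $|B|>0$. This can fail when $\dim_H(K)=n$.
\end{enumerate}
\end{thm}

We do not settle the finer question, raised in \cite[Section 3]{Ke}, of whether $|S|>0$ forces $|B|>0$. We do show that a counterexample would have very little room.

\begin{thm}\label{int:gauge}
There is a constant $A$ with the following property. If $B,S$ are as in Theorem \ref{int:bounds} and $|S|>0$, then $\cH^h(B)>0$ for the gauge function given near $0$ by $h(t)=t^n\exp\big(A(\log\log\frac1t)^2\big)$.
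\end{thm}

All of the lower bounds come from one estimate for the averages $T_r$.

\begin{thm}\label{int:smooth}
Let $0<\rho\leq\frac13$. There are $A,\kappa>0$ and $\gamma_\rho>1$, with $\gamma_{1/3}=\gamma$, such that the following hold for every $N\geq2$ and every Schwartz function $f$ on $\R^n$ with spectrum in $\{N/2\leq|\xi|\leq2N\}$.
\begin{enumerate}
\item For every $1\leq p<\infty$,
\[\int_{1/2}^3\|T_rf\|_p^p\,dr\leq A^pN^{-1+Ae^{-\kappa p}}\|f\|_p^p.\]
\item For every $\eps>0$ there is $p=p(\eps,\rho,n)<\infty$ such that, with $q=\gamma_\rho p$,
\[\int_{1/2}^3\|T_rf\|_q^q\,dr\leq A_\eps N^{-1+\eps}\|f\|_p^q.\]
\end{enumerate}
\end{thm}

Apart from the exact constant, nothing is special to the middle-third set. For $n=1$ the last theorem covers every self-similar set with more than one point, with no separation condition.

\begin{thm}\label{int:selfsim}
Let $T\subseteq\R^n$ be the attractor of finitely many maps $x\mapsto\lambda_ix+b_i$, where $\lambda_i\in\R$ and $0<|\lambda_i|<1$, and suppose that $T$ lies in no hyperplane. There is $c_T>0$ with the following property. Let $K\subseteq\R^n\times(0,\infty)$ be nonempty, let $d=\dim_H(K)$, and suppose that $x+rT\subseteq B$ for all $(x,r)\in K$. Then $\dim_H(B)\geq d+c_T(n-d)$ if $d\leq n$, and $|B|>0$ if $d>n$. In particular, Corollary \ref{int:KS} holds with $T$ in place of $C^n$.
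\end{thm}

For $T=C^n$ and a set of centers of dimension $s$, the complete picture is as follows.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c}
Notion of Size & Least possible size of $B$\\ \hline
$\dim_H$ & $\alpha n+(1-\alpha)s$\\
$\dim_P$ & $\alpha n+(1-\alpha)s$\\
$\ubd$ & $\max\{\alpha n,s\}$\\
$\lbd$ & $\max\{\alpha n,s\}$
\end{tabular}
\end{center}

\subsection{Structure of the Paper}

Section \ref{sec:disc} contains the statements about finitely many digits, including the main lemma. Section \ref{sec:primer} lists the standard facts we use. Theorem \ref{int:smooth} is proved in Section \ref{sec:avg} and converted there into a covering estimate. The lower bounds follow in Sections \ref{sec:haus} and \ref{sec:pack}, and the matching examples are in Section \ref{sec:con}. Section \ref{sec:selfsim} treats other self-similar sets.

\section{Discrete Results}\label{sec:disc}

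We begin with the construction. As in \cite{Th}, it prescribes zero digits in chosen places, but here the zeros are placed in the centers.

\begin{lem}[Digit Construction]\label{digit}
Let $D\subseteq\{1,\dots,m\}$ have $d$ elements and be a union of $e$ runs of consecutive integers. Put
\[S'=\Big\{\sum_{i\in D}a_i3^{-i}:a_i\in\{-1,0,1\}\Big\},\qquad C'=\Big\{\sum_{i=1}^m\sigma_i3^{-i}:\sigma_i=\pm1\Big\}.\]
Then $\#S'=3^d$ and $\#(S'+C')\leq2^e3^d2^{m-d}$.
\end{lem}

\begin{proof}
The first claim is uniqueness of balanced ternary expansions. In an element of $S'+C'$, a run of $D$ of length $\ell$ ending at $i$ contributes $3^{-i}$ times an integer of absolute value at most $3^\ell-1$. This leaves fewer than $2\cdot3^\ell$ possibilities for the run. Each position outside $D$ has two possibilities.
\end{proof}

The main lemma goes in the opposite direction. In its statement the radius $v$ has $k$ digits in base $1/\rho$, so the trivial bound for the integral is $\rho^{-k}\|f\|_p^p$. The lemma replaces the $1/\rho$ choices for each digit by barely more than one.

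\begin{lem}[Forced Digit Lemma]\label{forced}
There is an absolute constant $\rho_0\in(0,\frac13]$ such that for each $0<\rho\leq\rho_0$ there are $\eta,\kappa,A>0$ with the following property. Let $f$ be a Schwartz function on $\R$ with spectrum in $[1-\eta,1+\eta]$, and put
\[F_k(x,v)=M_vM_{\rho v}\cdots M_{\rho^{k-1}v}f(x),\qquad F_0(x,v)=f(x).\]
Then for all $k\geq0$, all $1\leq p<\infty$ and every interval $V$ of length $\rho^{-k}$,
\[\int_V\int_\R|F_k(x,v)|^p\,dx\,dv\leq A^p(1+Ae^{-\kappa p})^k\|f\|_p^p.\]
\end{lem}

\begin{proof}
We will choose $\rho_0,\eta,\kappa\leq\frac13$. For $P=(x,v)$ let $P_\pm=(x\pm v,\rho v)$. These points describe the two halves of the copy described by $P$, and
\begin{equation}\label{recursion}
F_{k+1}(P)=\tfrac12\big(F_k(P_+)+F_k(P_-)\big).
\end{equation}
Define
\[w(u,h)=(1+\eta|u|+|h|)^{-3},\qquad F_k^*(P)=\sup_{Q\in\R^2}|F_k(Q)|\,w(P-Q).\]

The bounded function $G(x,v)=e^{-ix}F_k(x,v)$ has spectrum in $[-\eta,\eta]\times[-2,2]$, because $(1+\eta)/(1-\rho)\leq2$. Hence $G$ equals its convolution with $\eta\phi(\eta u)\phi(h)$, where $\phi$ is a fixed Schwartz function with $\widehat\phi=1$ on $[-2,2]$. Differentiating the kernel gives $|\partial_xG|\leq A_0\eta F_k^*(P)$ and $|\partial_vG|\leq A_0F_k^*(P)$ on $P+[-4,4]^2$, with $A_0\geq1$ absolute. So
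\begin{equation}\label{phase}
\big|F_k(P+(u,h))-e^{iu}F_k(P)\big|\leq A_0(4\eta+|h|)F_k^*(P)\qquad(|u|,|h|\leq4).
\end{equation}
Set $\rho_0=1/(8A_0)$. Given $\rho\leq\rho_0$, choose $\eta$ and $\kappa$ so small that
\begin{equation}\label{choice}
24\sqrt\kappa+32A_0\eta\leq\rho.
\end{equation}

Call two points of $\R^2$ \emph{close} if their difference $(u,h)$ satisfies
\[|h|\leq\rho\quad\mbox{and}\quad|u|\leq1+2|h|.\]
Call a finite set $\cP\subseteq\R^2$ \emph{$k$-admissible} if no two distinct points of $\cP$ are close and their second coordinates all lie in one interval of length $\rho^{-k}$. Let
\[\Sigma_k=\sup\Big\{\sum_{P\in\cP}|F_k(P)|^p:\cP\mbox{ is $k$-admissible}\Big\}.\]
No two distinct points of a translate of $3\Z\times\Z$ are close. Averaging over translates shows that the integral in the lemma is at most $3\Sigma_k$. Any two points in a square of side $\rho$ are close, so the sampling inequality (Theorem \ref{sampling} below) gives $\Sigma_0\leq A^p\|f\|_p^p$. It therefore suffices to prove
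\begin{equation}\label{step}
\Sigma_{k+1}\leq(1+Ae^{-\kappa p})\Sigma_k.
\end{equation}

Let $\cP$ be $(k+1)$-admissible. Put $H(P)=\max\{F_k^*(P_+),F_k^*(P_-)\}$. Call $P\in\cP$ \emph{tight} if $|F_{k+1}(P)|>e^{-\kappa}H(P)$, and \emph{loose} otherwise.

\medskip\noindent\emph{Case 1: tight points.}
If $P$ is tight, then (\ref{recursion}) and the parallelogram law give
\begin{equation}\label{aligned}
|F_k(P_+)+F_k(P_-)|\geq H(P)>0,\qquad|F_k(P_+)-F_k(P_-)|\leq3\sqrt\kappa\,H(P).
\end{equation}
We claim that $\{P_+:P\mbox{ tight}\}$ and $\{P_-:P\mbox{ tight}\}$ are both $k$-admissible. The condition on second coordinates is clear. Suppose that $P$ and $P'=P+(u,h)$ are tight and that, for one choice of sign, $P_\pm$ and $P'_\pm$ are close. We must show that $P=P'$.

Since $P'_\pm-P_\pm=(u\pm h,\rho h)$, we have $|h|\leq1$ and
\begin{equation}\label{ubound}
|u|\leq1+2\rho|h|+|h|\leq1+2|h|.
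\end{equation}
In particular $|u+h|,|u-h|\leq4$. By symmetry we may assume $H(P')\leq H(P)=:H$. Write $a=F_k(P_+)$ and $b=F_k(P_-)$. By (\ref{phase}), the numbers $F_k(P'_+)$ and $F_k(P'_-)$ are within $A_0(4\eta+\rho|h|)H$ of $e^{i(u+h)}a$ and $e^{i(u-h)}b$ respectively. So (\ref{aligned}) for $P'$ gives
\[|e^{ih}a-e^{-ih}b|\leq\big(3\sqrt\kappa+8A_0\eta+2A_0\rho|h|\big)H.\]
On the other hand $e^{ih}a-e^{-ih}b=(a-b)\cos h+i(a+b)\sin h$, so (\ref{aligned}) for $P$ gives
\[|e^{ih}a-e^{-ih}b|\geq\big(\tfrac12|h|-3\sqrt\kappa\big)H.\]
As $2A_0\rho\leq\frac14$, these two inequalities and (\ref{choice}) imply $|h|\leq\rho$. This is the forced digit. With (\ref{ubound}) it shows that $P$ and $P'$ are close, so $P=P'$ and the claim holds. By (\ref{recursion}) and convexity,
\[\sum_{P\text{ tight}}|F_{k+1}(P)|^p\leq\frac12\sum_{P\text{ tight}}\big(|F_k(P_+)|^p+|F_k(P_-)|^p\big)\leq\Sigma_k.\]

\medskip\noindent\emph{Case 2: loose points.}
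For $z\in\Z^2$ let $m(z)$ be the supremum of $|F_k|^p$ on the square $z+[0,1)^2$. The sum of $m(z)$ over the squares meeting any horizontal strip of height $\rho^{-k}$ is at most $48\Sigma_k$. Indeed, points chosen from finitely many of these squares, one from each, lie in three strips of that height. Sorting them by strip and by the class of $z$ modulo $4\Z^2$ produces $k$-admissible sets.

Each square contains $O(1)$ of the points $P_+$ with $P\in\cP$, since its preimage under $P\mapsto P_+$ has diameter $O(1)$. If $P_+\in z+[0,1)^2$, then, using $w^p\leq w$,
\[F_k^*(P_+)^p\leq27\sum_{z'\in\Z^2}w(z')\,m(z+z').\]
The points $P_+$ lie in a strip of height $\rho^{-k}$, and $w$ is summable over $\Z^2$. Hence $\sum_{P\in\cP}F_k^*(P_+)^p\leq A\Sigma_k$, with $A$ independent of $p$ and $k$. The same holds for $P_-$, so
\[\sum_{P\text{ loose}}|F_{k+1}(P)|^p\leq e^{-\kappa p}\sum_{P\in\cP}H(P)^p\leq Ae^{-\kappa p}\Sigma_k.\]
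Adding the two cases proves (\ref{step}).
\end{proof}

The exponent $\gamma$ enters through an elementary inequality. It belongs to a family familiar from the olympiad literature (see \cite{Ci}), and we include a proof.

\begin{lem}[Three-point Lemma]\label{three}
Let $\tau=\gamma/2$. If $a,b,c\geq0$ and $a+b+c=3$, then $(ab)^\tau+(bc)^\tau+(ca)^\tau\leq3$.
\end{lem}

\begin{proof}
Note that $1<\tau<2$ and $(9/4)^\tau=3$. The latter settles the case in which a variable vanishes. At an interior maximum, Lagrange multipliers show that the strictly concave function
\[t\mapsto(a^\tau+b^\tau+c^\tau)t^{\tau-1}-t^{2\tau-1}\]
takes the same value at $a$, $b$ and $c$. So two of the variables are equal, say $a=b$ and $c=ta$. The expression to be bounded is then
\[\Phi(t)=9^\tau\frac{1+2t^\tau}{(2+t)^{2\tau}},\]
and $\Phi'(t)$ has the sign of $\psi(t)=2t^{\tau-1}-t^\tau-1$. The function $\psi$ is strictly concave, with $\psi(0)=-1$, $\psi(1)=0$ and $\psi'(1)=\tau-2<0$. Thus for some $t_0\in(0,1)$, $\Phi$ decreases on $[0,t_0]$, increases on $[t_0,1]$ and decreases on $[1,\infty)$. Since $\Phi(0)=\Phi(1)=3$, we are done.
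\end{proof}

In the next lemma, norms are taken with respect to uniform probability measures.

\begin{lem}[Product Lemma]\label{product}
For every $\eps>0$ the following holds for all sufficiently large $p$. Let $G$ be an abelian group of order $3^m$, and let $v_1,\dots,v_m\in G$ be such that $v_1,\dots,v_i$ generate a subgroup of order $3^i$ for each $i$. Then for every $J\subseteq\{1,\dots,m\}$ and every function $g$ on $G$,
\[\Big\|\prod_{i\in J}M_{v_i}\,g\Big\|_{\gamma p}^p\leq(1+\eps)^m\,3^{m-\#J}\,\|g\|_p^p.\]
\end{lem}

\begin{proof}
We may assume $g\geq0$. First let $m=1$. If $J$ is empty, use $\|g\|_\infty^p\leq3\|g\|_p^p$. Otherwise normalize so that the values $a,b,c$ of $g^p$ sum to $3$. The values of $(M_{v_1}g)^p$ are $\big(\frac{a^{1/p}+b^{1/p}}2\big)^p$ and its two analogues. As $p\to\infty$ these decrease to $\sqrt{ab},\sqrt{bc},\sqrt{ca}$, uniformly on the simplex by Dini's theorem. By Lemma \ref{three}, $\|M_{v_1}g\|_{\gamma p}^p\leq1+\eps$ for all large $p$, uniformly in $g$.

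Fix such a $p$ and induct on $m$. Let $G_1$ be generated by $v_1$. Write the operator as $UU'$, where $U$ is $M_{v_1}$ or the identity according as $1\in J$ or not. Let $\Lambda$ be $1+\eps$ or $3$ accordingly. The function $\tilde g(x)=\|g\|_{L^p(x+G_1)}$ lives on $G/G_1$, and $\|\tilde g\|_p=\|g\|_p$. The case $m=1$ and Minkowski's inequality give
\[\|UU'g\|_{L^{\gamma p}(x+G_1)}\leq\Lambda^{1/p}\|U'g\|_{L^p(x+G_1)}\leq\Lambda^{1/p}\,U'\tilde g(x).\]
Take $L^{\gamma p}$ norms over $G/G_1$ and apply the inductive hypothesis.
\end{proof}

\section{Dimension Theory and Fourier Primer}\label{sec:primer}

The following facts can be found in \cite[Chapters 2--4]{Fa}. Hausdorff and packing dimension are countably stable and do not increase under Lipschitz maps. The packing dimension of $X$ is the infimum of $\sup_i\ubd(X_i)$ over countable covers of $X$ by compact sets $X_i$. If $X$ carries a probability measure giving mass $O(\delta^t)$ to each ball of radius $\delta$, then $\dim_H(X)\geq t$.

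We use Hausdorff measure in the following form. Here $h$ is either $t^b$ with $b>0$ or the gauge function of Theorem \ref{int:gauge}.

\begin{lem}\label{limsup}
If $\cH^h(B)=0$, there are sets $X_j$, each a union of at most $1/h(2^{-j})$ closed balls of radius $2^{-j}$, such that every point of $B$ lies in infinitely many $X_j$.
\end{lem}

\begin{proof}
For each $i\geq1$, cover $B$ by small balls whose radii $t$ are powers of $2$ and satisfy $\sum h(t)\leq2^{-i}$. Pool these covers and group the balls by radius.
\end{proof}

Next is the Plancherel--P\'olya inequality. It follows from Jensen's inequality on writing $g$ as its convolution with a Schwartz kernel of width $\delta$.

\begin{thm}[Sampling Inequality]\label{sampling}
Let $1\leq p<\infty$, and let $g$ be a Schwartz function on $\R^n$ with spectrum in $\{|\xi|\leq10/\delta\}$. Then for every grid of cubes $Q$ of side $\delta$,
\[\delta^n\sum_Q\sup_Q|g|^p\leq A^p\|g\|_p^p.\]
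\end{thm}

The last result is needed only for $\rho\neq\frac13$, that is, only for Theorem \ref{int:selfsim} and the corresponding case of Theorem \ref{int:smooth}.

\begin{thm}[Christ \cite{Ch}]\label{christ}
Let $n=1$ and $0<\rho\leq\frac13$. There is $\theta>1$ such that convolution with $\mu_\rho$ is bounded from $L^2(\R)$ to $L^{2\theta}(\R)$.
\end{thm}

The version on the circle and the version on the line are equivalent, by cutting functions into pieces supported on unit intervals. Minkowski's inequality extends the bound to $\R^n$, one coordinate at a time. Since $|\mu_\rho*g|^{p/2}\leq\mu_\rho*|g|^{p/2}$, convolution with $\mu_\rho$ is also bounded from $L^p(\R^n)$ to $L^{\theta p}(\R^n)$ for all $p\geq2$.

\section{Averaging and Covering Estimates}\label{sec:avg}

\begin{proof}[Proof of Theorem \ref{int:smooth}]
Fix an integer $L\geq2$ with $\rho^L\leq\rho_0$, and let $k$ be the least integer with $\rho^{-Lk}\geq N$. Let $T'_r$ be the product of the factors of $T_r$ from generations $L,2L,\dots,kL$. We first show that
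\begin{equation}\label{sparse}
\int_{1/2}^3\|T'_rf\|_p^p\,dr\leq A_L^pN^{-1+A_Le^{-\kappa p}}\|f\|_p^p,
\end{equation}
where $\eta$ and $\kappa$ are given by Lemma \ref{forced} for the ratio $\rho^L$.

By a smooth partition of unity in frequency, $f$ is a sum of $O_L(1)$ Schwartz functions $g$ with $\|g\|_p\leq A_L\|f\|_p$. We may arrange that each $g$ has spectrum in a slab $|\xi_\ell-\lambda|\leq\eta|\lambda|$, for some coordinate $\ell$ and some $\lambda$ with $N/(2\sqrt n)\leq|\lambda|\leq2N$. The factors of $T'_r$ in the other coordinate directions are contractions on $L^p$, so we discard them. On each line parallel to $e_\ell$, dilation by $\lambda$ turns what remains into the function $F_k$ of Lemma \ref{forced}, with $v=\lambda\rho^Lr$. This $v$ ranges over an interval of length at most $5\rho^{-Lk}$, and $k=O(\log N)$. The lemma and Fubini's theorem give (\ref{sparse}), the factor $N^{-1}$ coming from $dr=dv/(|\lambda|\rho^L)$. The other factors of $T_r$ are also contractions, so part (1) follows.

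For part (2) with $\rho\neq\frac13$, keep $L$ fixed. The generations $i\equiv1\pmod L$ are not used in $T'_r$, and their product is convolution with a dilate of $\mu_{\rho^L}$. Let $\gamma_\rho$ be the exponent $\theta$ of Theorem \ref{christ} for the ratio $\rho^L$. For $p\geq2$ and $r\in[\frac12,3]$,
\[\|T_rf\|_q^q\leq A_p\|T'_rf\|_p^q\leq A_p\|T'_rf\|_p^p\,\|f\|_p^{q-p}.\]
Now apply (\ref{sparse}) with $p$ large.

Finally let $\rho=\frac13$ and $q=\gamma p$. Put $m=Lk$, and let $T''_r$ be the product of the factors from the generations $i\leq m$ not divisible by $L$. Identify a grid $u+r3^{-m}\Z^n$ with $\Z^n$, giving each point mass $3^{-mn}$. On this grid $T''_r$ is a product of averages $M_v$ with $v=3^{m-i}e_\ell$. Listed in order of increasing $i$, the $mn$ vectors $3^{m-i}e_\ell$ with $1\leq i\leq m$ satisfy the hypothesis of Lemma \ref{product} in $(\Z/3^m\Z)^n$, and $T''_r$ omits $kn$ of them.

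Let $\eps'>0$, let $p$ be large in terms of $\eps'$, and put $\Lambda=(1+\eps')^{mn}3^{kn}$. If $g\geq0$ is supported in a box of side $3^m$ in $\Z^n$, then periodizing and applying Lemma \ref{product} gives $\|T''_rg\|_{\ell^q}\leq\Lambda^{1/p}\|g\|_{\ell^p}$. For general $g$, tile $\Z^n$ by such boxes. Each value of $T''_rg$ involves at most $3^n$ of them, and $q\geq p$, so
\[\|T''_rg\|_{\ell^q}\leq3^n\Lambda^{1/p}\|g\|_{\ell^p}.\]
Take for $g$ the restriction of $T'_rf$ to the grid. By Theorem \ref{sampling}, $\|g\|_{\ell^p}\leq A\|T'_rf\|_p$ for every $u$. Averaging $q$th powers over $u$, we get
\[\|T_rf\|_q^q\leq\|T''_rT'_rf\|_q^q\leq A_p\Lambda^\gamma\|T'_rf\|_p^q\leq A_p\Lambda^\gamma\|T'_rf\|_p^p\,\|f\|_p^{q-p}.\]
Choose $L$ large and $\eps'$ small so that $\Lambda^\gamma=O_\eps(N^{\eps/2})$. Then choose $p$ so large that $A_Le^{-\kappa p}\leq\eps/2$, and apply (\ref{sparse}).
\end{proof}

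Fix a Schwartz function $\varphi$ on $\R^n$ with $\widehat\varphi=1$ on $\{|\xi|\leq1\}$ and spectrum in $\{|\xi|\leq2\}$. Let $\varphi_k(x)=2^{kn}\varphi(2^kx)$. For integrable $f$ put $f_0=f*\varphi_0$ and $f_k=f*(\varphi_k-\varphi_{k-1})$ for $k\geq1$, and define
\[E_k(f,\lambda)=\{(x,r)\in\R^n\times[1,2]:|T_rf_k(x)|\geq\lambda\}.\]

\begin{lem}\label{level}
Let $0\leq f\leq1$ be integrable, $0<\lambda\leq1$ and $k\geq0$. For all $p\geq1$ and $\eps>0$,
\begin{align}
\cN(E_k(f,\lambda),2^{-k})&\leq(A/\lambda)^{p+n+1}\,2^{k(n+Ae^{-\kappa p})}\,\|f\|_1,\label{level1}\\
\cN(E_k(f,\lambda),2^{-k})&\leq A_\eps\lambda^{-A_\eps}\,2^{k(n+\eps)}\,\|f\|_1^{\gamma_\rho}.\label{level2}
\end{align}
\end{lem}

\begin{proof}
The function $(x,r)\mapsto T_rf_k(x)$ is $O(2^k)$-Lipschitz. Around the points of a $2^{-k}$-separated subset of $E_k(f,\lambda)$, the balls of radius $c\lambda2^{-k}$ are therefore disjoint subsets of $\R^n\times[\frac12,3]$ on which $|T_rf_k(x)|\geq\lambda/2$. So for every $q\geq1$,
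\[\cN(E_k(f,\lambda),2^{-k})\leq(A/\lambda)^{q+n+1}2^{k(n+1)}\int_{1/2}^3\|T_rf_k\|_q^q\,dr.\]
For $k\geq1$, Theorem \ref{int:smooth} applies to $f_k$ with $N=2^k$, by approximating $f$ in $L^p$ by Schwartz functions. Both claims follow, since $\|f_k\|_p^p\leq A^p\|f\|_p^p\leq A^p\|f\|_1$. For $k=0$, use Young's inequality instead.
\end{proof}

For a compact set $X\subseteq\R^n$ and $0<\lambda\leq1$, let
\[K(X,\lambda)=\big\{(x,r)\in\R^n\times[1,2]:\mu_\rho\{y:x+ry\in X\}\geq\lambda\big\}.\]

\begin{lem}[Covering Lemma]\label{cover}
For every $j\geq1$, $K(X,\lambda)$ is contained in a union $E_0\cup\dots\cup E_j$, where $\cN(E_k,2^{-k})\leq2^{kn}\Theta$ and $\Theta$ can be taken to be either of
\[\Theta_1=(Aj/\lambda)^{A\log(2j)}\,|X(2^{-j})|,\qquad\Theta_2=A_\eps(j/\lambda)^{A_\eps}\,2^{\eps j}\,|X(2^{-j})|^{\gamma_\rho}.\]
Here $\eps>0$ is arbitrary.
\end{lem}

\begin{proof}
Fix a Schwartz function $\chi\geq0$ with integral $1$, spectrum in the unit ball, and $\chi(0)>0$. Let $f$ be the convolution of the indicator function of $X(2^{-j})$ with $2^{jn}\chi(2^j\cdot)$. Then $0\leq f\leq1$, $f\geq c$ on $X$, $\|f\|_1=|X(2^{-j})|$, and $f=f_0+\dots+f_j$. If $(x,r)\in K(X,\lambda)$, then $T_rf(x)\geq c\lambda$, so $(x,r)$ lies in one of the sets $E_k=E_k(f,c\lambda/(j+1))$ with $k\leq j$. We obtain $\Theta_1$ from (\ref{level1}) with $p=1+\kappa^{-1}\log j$, and $\Theta_2$ from (\ref{level2}).
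\end{proof}

\section{Hausdorff Results}\label{sec:haus}

The lower bounds of Theorem \ref{int:family} are the case $\rho=\frac13$ of the following theorem, since $1/\gamma=1-\alpha$.

\begin{thm}\label{haus}
Let $0<\rho\leq\frac13$, let $K\subseteq\R^n\times(0,\infty)$ be nonempty, and suppose that $x+rC_\rho^n\subseteq B$ for all $(x,r)\in K$. Put $d=\min\{n,\dim_H(K)\}$. Then
\[n-\dim_H(B)\leq\frac{n-d}{\gamma_\rho}.\]
If $\dim_H(K)>n$, then $|B|>0$.
\end{thm}

\begin{proof}
By countable stability and dilation we may assume $K\subseteq\R^n\times[1,2]$.

Suppose the inequality fails. Then we can choose $b>\dim_H(B)$, $t\in[0,n]$ and $\eps>0$ with
\[n-t+\eps<\gamma_\rho(n-b)\quad\mbox{and}\quad\cH^t(K)>0.\]
Here we take $t$ slightly less than $d$ if $d>0$, and $t=0$ otherwise. Lemma \ref{limsup} gives compact sets $X_j$ with $|X_j(2^{-j})|=O(2^{-j(n-b)})$ that cover each point of $B$ infinitely often. For $(x,r)\in K$ the series $\sum_j\mu_\rho\{y:x+ry\in X_j\}$ diverges. Therefore
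\begin{equation}\label{often}
\mbox{every point of $K$ lies in $K(X_j,j^{-2})$ for infinitely many $j$.}
\end{equation}
Lemma \ref{cover} covers $K(X_j,j^{-2})$ by balls whose radii have $t$th powers summing to at most
\[\sum_{k=0}^j2^{k(n-t)}\Theta_2\leq A_\eps j^{A_\eps}\,2^{j(n-t+\eps-\gamma_\rho(n-b))}.\]
This is summable in $j$. With (\ref{often}) it gives $\cH^t(K)=0$, a contradiction.

For the second statement, suppose $|B|=0$ and let $t>n$. Let $f$ be the indicator function of an open set $U\supseteq B$ of finite measure. The functions $f*\varphi_j$ are uniformly bounded and tend to $1$ at every point of $U$. So $\sum_{k\geq0}T_rf_k(x)=1$ for each $(x,r)\in K$, and hence
\[K\subseteq\bigcup_{k\geq0}E_k\big(f,\tfrac12(k+1)^{-2}\big).\]
Fix $p$ so large that $n+Ae^{-\kappa p}<t$. By (\ref{level1}), $K$ is covered by balls whose radii have $t$th powers summing to $O_t(|U|)$. Since $|U|$ can be arbitrarily small, $\cH^t(K)=0$. Thus $\dim_H(K)\leq n$.
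\end{proof}

\begin{cor}[Theorem \ref{int:bounds} part 1 and Corollary \ref{int:KS} in the Introduction]
If $B$ contains a scaled copy of $C^n$ around every point of a nonempty set $S$, then $\dim_H(B)\geq\alpha n+(1-\alpha)\dim_H(S)$. If also $B=S$, then $\dim_H(B)=n$.
\end{cor}

\begin{proof}
The set $K=\{(x,r):x\in S,\ r>0,\ x+rC^n\subseteq B\}$ projects onto $S$, so $\dim_H(K)\geq\dim_H(S)$. Apply Theorem \ref{haus}. When $B=S$ the inequality reads $\alpha\dim_H(B)\geq\alpha n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int:gauge}]
Suppose $\cH^h(B)=0$. This condition is invariant under dilation, so it is enough to show that the set $S'$ of centers admitting a radius in $[1,2]$ is null. Take $X_j$ from Lemma \ref{limsup}. For large $j$,
\[|X_j(2^{-j})|\leq\exp\big(-\tfrac A2(\log j)^2\big),\]
where $A$ is the constant in $h$. By Lemma \ref{cover} with $\Theta_1$, the projection of $K(X_j,j^{-2})$ to $\R^n$ has measure at most $\exp(A_1(\log j)^2)|X_j(2^{-j})|$, where $A_1$ depends only on $n$. If $A\geq2A_1+2$, these measures are summable. As in (\ref{often}), each point of $S'$ lies in infinitely many of the projections, so $|S'|=0$.
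\end{proof}

\section{Packing and Box-Counting Estimates}\label{sec:pack}

In this section $\rho=\frac13$. Subdividing the balls in Lemma \ref{cover} shows that the projection of $K(X,\lambda)$ to $\R^n$ is covered by
\begin{equation}\label{onescale}
O(j\,2^{jn}\Theta)\quad\mbox{balls of radius }2^{-j}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{int:bounds} part 2]
Let $b>\dim_P(B)$, and cover $B$ by compact sets $X_i$ with $\ubd(X_i)<b$. Each copy $x+rC^n\subseteq B$ gives positive mass to some $X_i$. So $S$ is a countable union of nonempty sets $S'$, each of which, after a dilation by a power of $2$, lies in the projection of some $K(X,\lambda)$ with $\ubd(X)<b$. For large $j$ we have $|X(2^{-j})|\leq2^{-j(n-b)}$. Using (\ref{onescale}) with $\Theta_2$ and letting $\eps\to0$, we get $\ubd(S')\leq n-\gamma(n-b)$. Hence $\dim_P(S)\leq n-\gamma(n-b)$. Let $b$ decrease to $\dim_P(B)$ and rearrange.
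\end{proof}

\begin{proof}[Proof of Theorem \ref{int:bounds} part 3]
The bound $\alpha n$ holds because $B$ contains a copy of $C^n$. For the other bound, choose a radius for each center. The radii are bounded because $B$ is. Let $\delta=2^{-j}$ with $j$ large.

The centers with radius at most $2\delta$ are within $O(\delta)$ of $B$, so they are covered by $O(\cN(B,\delta))$ balls of radius $\delta$. The others fall into $O_B(j)$ classes according to the range $[2^{-l},2^{1-l}]$ containing the radius, where $l<j$. For each class, dilate by $2^l$ and use (\ref{onescale}) with $\Theta_1$, $\lambda=1$, $X=2^l\overline B$, and $j-l$ in place of $j$. Summing over the classes gives
\[\cN(S,2^{-j})\leq\exp\big(O_B((\log j)^2)\big)\,\cN(B,2^{-j}).\]
The extra factor is $2^{o(j)}$, so both the upper and the lower dimension bounds follow.
\end{proof}

\section{Constructions}\label{sec:con}

For $D\subseteq\N$ define the compact sets
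\[S_D=\Big\{\sum_{i\in D}a_i3^{-i}:a_i\in\{-1,0,1\}^n\Big\},\qquad B_D=S_D+C^n.\]
Let $d(m)$ and $e(m)$ be the numbers of elements and of maximal runs in $D\cap\{1,\dots,m\}$. Applying Lemma \ref{digit} in each coordinate gives
\begin{equation}\label{count}
\cN(S_D,3^{-m})=O\big(3^{nd(m)}\big),\qquad\cN(B_D,3^{-m})=O\Big(\big(2^{e(m)}3^{d(m)}2^{m-d(m)}\big)^n\Big).
\end{equation}
Choosing the digits independently and uniformly defines a measure on $S_D$ that gives mass $O(3^{-nd(m)})$ to each ball of radius $3^{-m}$. So if $D$ has density $\theta$, all four dimensions of $S_D$ equal $\theta n$.

\begin{proof}[Proof of Theorem \ref{int:con} for Hausdorff and packing dimension]
Let $\theta=s/n$, and let $D$ consist of the integers in $\bigcup_{j\geq1}[j^2,j^2+\theta(2j+1))$. Then $D$ has density $\theta$ and $e(m)=O(\sqrt m)$. So $S_D$ has dimension $s$, and by (\ref{count}),
\[\ubd(B_D)\leq n\big(\theta+(1-\theta)\alpha\big)=\alpha n+(1-\alpha)s.\]
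The Hausdorff and packing dimensions of $B_D$ are no larger, so Theorem \ref{int:bounds} gives equality for both.
\end{proof}

\begin{proof}[Proof of the last sentence of Theorem \ref{int:family}]
Let $D$ omit exactly the numbers $j^2$ and $j^2+1$ for $j\geq2$. Then $K=S_D\times\{1\}$ has Hausdorff dimension $n$. For $m=j^2+1$ we have $e(m)=j-1$ and $m-d(m)=2(j-1)$, so (\ref{count}) gives $|B_D|=O((8/9)^{nj})$. Hence $|B_D|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int:con} for box-counting dimension]
Choose a countable compact set $S=\{x_1,x_2,\dots\}$ with $\dim_B(S)=s$. For $0<s<n$, the $n$th power of $\{0\}\cup\{k^{-a}:k\geq1\}$ with $n/(1+a)=s$ will do. For $s=n$ use $1/\log(k+1)$ in place of $k^{-a}$, and for $s=0$ use a point. Let
\[B=S\cup\bigcup_i(x_i+2^{-i}C^n),\]
which is compact. The copies with $2^{-i}\leq\delta$ lie within $O(\delta)$ of $S$. Each of the others needs $O((2^{-i}/\delta)^{\alpha n})$ balls of radius $\delta$. Therefore $\cN(B,\delta)=O(\cN(S,\delta)+\delta^{-\alpha n})$, and $\dim_B(B)=\max\{\alpha n,s\}$.
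\end{proof}

\section{Other Self-Similar Sets}\label{sec:selfsim}

\begin{lem}\label{embed}
Let $T$ be as in Theorem \ref{int:selfsim}. Then $T\supseteq a+W(C_\rho^n)$ for some $a\in\R^n$, some invertible linear map $W$, and some $0<\rho<\frac13$.
\end{lem}

\begin{proof}
The affine hull of the fixed points of the defining maps is invariant under these maps, so it contains $T$. Hence we can choose maps $g_0,\dots,g_n$ among them, with ratios $\lambda_i$, whose fixed points $a_0,\dots,a_n$ are affinely independent. For $1\leq i\leq n$, the maps $g_0\circ g_i$ and $g_i\circ g_0$ differ by the constant vector $(1-\lambda_0)(1-\lambda_i)(a_0-a_i)$.

For $\sigma\in\{-1,1\}^n$, let $g_\sigma$ be the composition, in the order $i=1,\dots,n$, of $g_0\circ g_i$ if $\sigma_i=1$ and of $g_i\circ g_0$ if $\sigma_i=-1$. Then $g_\sigma(x)=\lambda x+b+W_0\sigma$, where $\lambda$ and $b$ do not depend on $\sigma$ and the $i$th column of $W_0$ is a nonzero multiple of $a_0-a_i$. So $W_0$ is invertible.

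Compose each $g_\sigma$ on the right with the same large odd power of $g_{(1,\dots,1)}$. This gives maps $x\mapsto\rho x+b'+W_0\sigma$ with $0<\rho<\frac13$, all sending $T$ into itself. Their attractor is $(1-\rho)^{-1}b'+\rho^{-1}W_0(C_\rho^n)$, and it is contained in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int:selfsim}]
Take $a,W,\rho$ from Lemma \ref{embed}. The set $W^{-1}B$ contains $x'+rC_\rho^n$ for every $(x',r)$ in the image of $K$ under the invertible linear map $(x,r)\mapsto(W^{-1}(x+ra),r)$. Theorem \ref{haus} gives both conclusions, with $c_T=1-1/\gamma_\rho$. If a nonempty set $Y$ contains a scaled copy of $T$ around each of its points, we get $\dim_H(Y)\geq\dim_H(Y)+c_T(n-\dim_H(Y))$, and so $\dim_H(Y)=n$.
\end{proof}

\end{document}
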